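\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Gal}{Gal}
\title{Random Fermat cubics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We obtain an asymptotic formula, of order $H^3/(\log H)^2$, for the number
of equations $ax^3+by^3+cz^3=0$ with coefficients bounded by $H$ that have
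a non-trivial rational solution. It follows that a locally soluble Fermat
cubic satisfies the Hasse principle with probability asymptotic to a
constant over $\log H$. The lower bound makes use of the recent
$3$-converse to the theorem of Gross--Zagier and Kolyvagin.
\end{abstract}

\maketitle

\section{Introduction}
Selmer's equation $3x^3+4y^3+5z^3=0$ has non-trivial solutions in every
completion of $\QQ$, but none in $\QQ$ (see \cite{Selmer}). To measure how
common such failures of the Hasse principle are among Fermat equations, put
\begin{align*}
 M_{k,\mathrm{loc}}(H)=\#\{&a,b,c\in\ZZ:\ 0<|a|,|b|,|c|\le H,\ ax^k+by^k+cz^k=0\\
 &\text{is non-trivially soluble in every completion of $\QQ$}\}
\end{align*}
and
\begin{align*}
 M_{k,\mathrm{glob}}(H)=\#\{&a,b,c\in\ZZ:\ 0<|a|,|b|,|c|\le H,\ ax^k+by^k+cz^k=0\\
 &\text{is non-trivially soluble in $\QQ$}\}.
\end{align*}
For $k=2$ the two quantities agree, and their order of magnitude was found
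by Guo \cite{Guo} and Hooley \cite{Hooley}. For $k\ge6$, Dietmann and
Marmon \cite{DM} deduced from the $abc$-conjecture that
$M_{k,\mathrm{glob}}(H)=o(M_{k,\mathrm{loc}}(H))$. The local problem is now
solved: refining an upper bound of Browning and Dietmann \cite{BD},
Koymans, Paterson, Santens and Shute \cite{KPSS} gave an asymptotic formula
for every $k$. They describe the global problem as being out of reach.

In this paper we solve the global problem in Selmer's case $k=3$. Here the
curves have genus one, so the $abc$-conjecture does not bound their
rational points, and one has to decide which locally soluble curves are
accounted for by Mordell--Weil groups.

\begin{thm}\label{main}
As $H\to\infty$ we have
\[
 M_{3,\mathrm{glob}}(H)\sim C\,\frac{H^3}{(\log H)^2},
 \qquad
 C=\frac{24\,\zeta(2)\,\zeta(3)^2}{\Gamma(1/3)^3\,\zeta(6)}=2.916\ldots.
\]
Almost all of the curves counted have a Jacobian of rank one.
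\end{thm}

By \cite[Theorem 1.1]{KPSS}, summed over the greatest common divisor of the
coefficients, $M_{3,\mathrm{loc}}(H)$ is asymptotic to a positive multiple
of $H^3/\log H$. This gives the exact frequency of the Hasse principle.

\begin{cor}
There is a constant $\kappa>0$ such that
\[
 \frac{M_{3,\mathrm{glob}}(H)}{M_{3,\mathrm{loc}}(H)}\sim\frac{\kappa}{\log H}
 \quad(H\to\infty).
\]
\end{cor}

This may be compared with Bhargava's theorem \cite{Bhargava} that, among
all plane cubics, success and failure both have positive lower density.

A locally soluble Fermat cubic defines an element of the Tate--Shafarevich
group of its Jacobian. Call the cubic \emph{unobstructed} if it is locally
soluble and this element is divisible by every power of $3$. Soluble cubics
are unobstructed. Let $M_{3,\mathrm{div}}(H)$ be the corresponding count of
unobstructed cubics.

\begin{thm}\label{div}
We have $M_{3,\mathrm{div}}(H)\sim CH^3/(\log H)^2$. For almost all of the
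curves counted, the $3^\infty$-Selmer group of the Jacobian has corank one.
\end{thm}

Theorem \ref{main} follows from Theorem \ref{div} and the next result,
since a divisible element of a finite $3$-group is zero.

\begin{prop}\label{converse}
Let $E/\QQ$ be an elliptic curve with complex multiplication whose
$3^\infty$-Selmer group has corank one. Then $E$ has rank one and
$\Sha(E/\QQ)$ is finite.
\end{prop}

This is the converse theorem of Fan and Wan \cite[Theorem 1.1]{FW},
combined with the theorem of Gross--Zagier and Kolyvagin. It is also a
special case of the main theorem of \cite{OA}; see also Kriz \cite{Kriz}.
These three works are preprints. They are needed only for the lower bound
and the rank assertion in Theorem \ref{main}. Theorem \ref{div}, and hence
the upper bound with the constant $C$, does not depend on them.

Theorem \ref{div} is deduced from Lemmas \ref{mean}, \ref{atypical},
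\ref{crude} and \ref{sharp}, which are proved in sections \ref{local},
\ref{boxes} and \ref{density}. Each prime $p\equiv1\pmod3$ dividing $abc$
imposes a local condition of probability $1/3$. A prime $p\equiv2\pmod 3$
imposes none, but it triples the size of a Selmer group, in which at most
one line typically comes from rational points. We show that this line is
equidistributed. Thus every prime costs a factor $1/3$, which explains the
exponent of $\log H$.

The strategy of varying the primes in a box, and of controlling higher
Cassels--Tate pairings through alternating sums over cubes, is due to Smith
\cite{Smith}; see also Koymans and Pagano \cite{KP}. The closest earlier
work is that of Koymans and Smith \cite{KS}, who treated the first pairing
in cubic twist families by means of a trilinear large sieve. We need
pairings of every level, conditioned on events whose probability is a
negative power of $\log H$, and so we need much smaller error terms than
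those of \cite{Smith}. To obtain them we use a presentation of a Galois
group in the manner of Koch \cite{Koch} to write each pairing in terms of
arithmetic Milnor invariants (see \cite{Morishita}). The invariants that
omit one of the varying primes are removed by the Cauchy--Schwarz inequality
for box norms (see \cite{Gowers}). The rest is handled by the prime number
theorem for non-real Hecke characters.

\section{Local considerations}\label{local}
Put $\omega=e^{2\pi i/3}$, $K=\QQ(\omega)$ and $\lambda=\omega-1$. A prime
$p\ne3$ is called split or inert according to its behaviour in $K$. As $-1$
is a cube, it suffices to consider $\ba=(a,b,c)\in\NN^3$ and to multiply by
$8$ at the end. We regard
\[
 n=abc,\qquad t=b/a
\]
as elements of $\QQ^*/\QQ^{*3}$. Let $E$ be the curve $x^3+y^3+nz^3=0$ with
origin $(1:-1:0)$. Its points with $z=0$ form the group
$E[\lambda]\cong\mu_3$, the kernel of an isogeny $\phi:E\to E'$ over $\QQ$.
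A class $u\in H^1(\QQ,\mu_3)=\QQ^*/\QQ^{*3}$ gives the torsor
\[
 C_u:\quad ux^3+u^{-1}y^3+nz^3=0
\]
(see \cite{Cassels1}), and $C_t$ is isomorphic to $ax^3+by^3+cz^3=0$. Let
$\cL_p\subset\QQ_p^*/\QQ_p^{*3}$ be the subgroup of those $u$ with
$C_u(\QQ_p)\neq\emptyset$, and put $\delta=\dim\cL_3$.

\begin{lemma}\label{conditions}
For $p\ne3$, the group $\cL_p$ consists of the classes of units if
$3\mid v_p(n)$, and is generated by $n$ otherwise. We have $\delta=0$ if
$n$ is a cube in $\QQ_3$, $\delta=2$ if $v_3(n)\equiv1\pmod3$, and
$\delta=1$ in the remaining cases.
\end{lemma}
\begin{proof}
A diagonal cubic is insoluble in $\QQ_p$ if the valuations of its
coefficients are pairwise incongruent modulo $3$. Otherwise it is
equivalent to $a'x^3+b'y^3+p^ec'z^3=0$, where $a',b',c'$ are units,
$0\le e\le2$ and $e\equiv v_p(n)\pmod 3$. For $p\ne3$, Hensel's lemma shows
that this is soluble if and only if $e=0$ or $a'/b'$ is a cube. For $p=3$
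the unit cubes are the units congruent to $\pm1$ modulo $9$. The equation
is then always soluble if $e=1$. If $e=2$ it is soluble precisely when
$a'/b'$ is a cube, and if $e=0$ precisely when two of $a',b',c'$ agree up
to a cube. The lemma follows on counting classes.
\end{proof}

Let $\cP$ be the set of primes $p\ne3$ with $3\nmid v_p(n)$, and let
$\cP^+$ and $\cP^-$ be its subsets of split and inert primes. Write
$\langle3,\cP\rangle$ for the $\FF_3$-subspace of $\QQ^*/\QQ^{*3}$ spanned
by $3$ and $\cP$, and $\ell_p(u)$ for $v_p(u)$ modulo $3$. By Lemma
\ref{conditions}, the $\phi$-Selmer group $S$ is the kernel of
\[
 \Lambda:\langle3,\cP\rangle\longrightarrow
 \bigoplus_{p\in\{3\}\cup\cP^+}(\QQ_p^*/\QQ_p^{*3})/\cL_p .
\]
Put
\[
 V=S/\langle n\rangle,\qquad d=|\cP^-|+\delta-2,\qquad
 \Sel=\Sel_{3^\infty}(E/\QQ).
\]

\begin{lemma}\label{selmer}
Suppose that $n$ is not a cube. Then $V$ embeds in $\Sel[3]$ and
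$\dim V\ge d$, with equality if and only if $\Lambda$ is onto. In that case
$V=\Sel[3]$.
\end{lemma}
\begin{proof}
The assertions on $\dim V$ follow by counting dimensions. Since
$E(\QQ)[3]=0$, we may identify $\Sel[3]$ with the $3$-Selmer group. There is
an exact sequence
\[
 0\to E'(\QQ)[\hat\phi]\to S\to\Sel[3]\to\Sel_{\hat\phi}(E'/\QQ),
\]
in which the first group has image $\langle n\rangle$. An element of the
last group is a cubic character of $\Gal(\overline\QQ/\QQ)$ that is
orthogonal to every $\cL_p$. It is therefore unramified outside
$\{3\}\cup\cP$. By reciprocity, its localisations at these primes are
jointly orthogonal to $\langle3,\cP\rangle$. If $\Lambda$ is onto they must
vanish, so the character is everywhere unramified, and hence trivial.
\end{proof}

Put $V_j=V\cap3^{j-1}\Sel$. The Cassels--Tate pairing
$\langle\,,\rangle$ on $\Sel$ is alternating, and its kernel is the maximal
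divisible subgroup (see \cite{Cassels4}). Its restriction to $V$ is an
$\FF_3$-valued alternating form $\beta_1$. If $V=\Sel[3]$, then for every
$j$ the rule
\[
 \beta_j(u,u')=\langle x,u'\rangle\qquad(x\in\Sel,\ 3^{j-1}x=u)
\]
defines an alternating form on $V_j$ with radical $V_{j+1}$. The curve
$C_t$ is unobstructed if and only if $t\in S$ and $t\in V_j$ for all $j$.

Call $\ba$ \emph{admissible} if $t\in\cL_3$ and there is no prime $p$ for
which $v_p(a),v_p(b),v_p(c)$ are pairwise incongruent modulo $3$. Locally
soluble triples are admissible, and for admissible triples
$t\in\langle3,\cP\rangle$. Define
\[
 w(\ba)=3^{2-\delta-|\cP|}=3^{-|\cP^+|-d}
\]
for admissible $\ba$, and $w(\ba)=0$ otherwise. From now on we write
$L=\log H$ and $r=\log\log H$.

\begin{lemma}\label{mean}
We have
\[
 \sum_{a,b,c\le H}w(\ba)\sim\frac C8\,\frac{H^3}{L^2},\qquad
 \sum_{a,b,c\le H}(-1)^dw(\ba)=o\Bigl(\frac{H^3}{L^2}\Bigr).
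\]
\end{lemma}
\begin{proof}
We have $w=\prod_pw_p$. For $p\ne3$ the factor $w_p$ is $1$, $1/3$ or $0$
according as the three valuations take one, two or three values modulo $3$.
The factor $w_3$ is $3^{2-\delta}$ if $t\in\cL_3$, and $0$ otherwise. Expand
$w_3$ and $(-1)^\delta w_3$ in cubic characters modulo $9$ of the parts of
$a,b,c$ prime to $3$. Both summands become finite linear combinations of
multiplicative functions of three variables. Each of these is the
convolution of a product $h_1(a)h_2(b)h_3(c)$ with a function $e$
satisfying $\sum|e(a,b,c)|(abc)^{-3/4}<\infty$. Here $h_i$ is completely
multiplicative and $h_i(p)=\psi_i(p)/3$ for a character $\psi_i$ modulo $9$.

By the Selberg--Delange method (see \cite[Chapter II.5]{Tenenbaum}),
$\sum_{a\le x}h_i(a)$ is $o(x(\log x)^{-2/3})$ unless $\psi_i$ is
principal, when it is asymptotic to
\[
 \frac{x(\log x)^{-2/3}}{\Gamma(1/3)}
 \prod_p\Bigl(1-\frac1p\Bigr)^{1/3}\Bigl(1-\frac{h_i(p)}p\Bigr)^{-1}.
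\]
In the second sum of the lemma every $\psi_i$ has even order, so there is
no main term. The first sum is asymptotic to
\[
 \frac{H^3}{\Gamma(1/3)^3L^2}\prod_p\Bigl(1-\frac1p\Bigr)^{-2}\int_{\ZZ_p^3}w_p .
\]
With $s=1/p$, the valuations take one value modulo $3$ with probability
$\pi_1$ and two values with probability $\pi_2$, where
\[
 \pi_1=\frac{1+s^3+s^6}{(1+s+s^2)^3},\qquad
 \pi_2=\frac{3(s+2s^2+2s^4+s^5)}{(1+s+s^2)^3}.
\]
For $p\neq3$ the integral is $\pi_1+\pi_2/3=(1-s+s^2)/(1+s+s^2)$. For $p=3$
the proof of Lemma \ref{conditions} shows that $w_3$ has mean $3$ on the
first event and mean $1$ on the second, so the integral is
$3(\pi_1+\pi_2/3)$. Finally
\[
 \frac{1-s+s^2}{(1-s)^2(1+s+s^2)}=\frac{1-s^6}{(1-s^2)(1-s^3)^2},
\]
so the Euler product equals $3\zeta(2)\zeta(3)^2/\zeta(6)$.
\end{proof}

\section{Local solubility in boxes}\label{boxes}
Let $\eps\le1/200$ be a positive absolute constant, to be fixed in Lemma
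\ref{atypical}. A prime $p$ is \emph{small} if $\log p\le L^\eps$, and then
we put $\alpha(p)=0$. Put $\eta=L^{-10}$ and divide $(\exp L^\eps,\infty)$
into intervals $(P,(1+\eta)P]$. For $p$ in such an interval put
$\alpha(p)=(\log\log P)/r$. The primes in one interval and one reduced
class modulo $9$ form a \emph{cell}. By the prime number theorem, a cell
with $P\le H$ has $\gg\eta P/\log P$ elements. A non-small prime is
\emph{middle} if $\alpha(p)\le1-2\eps$, and \emph{large} if
$\alpha(p)\ge1-\eps$. We write $p\prec q$ if $p$ is not small and
$\alpha(q)\ge\alpha(p)+\eps$.

We discard the triples for which
\begin{itemize}
\item $abc$ has two prime factors, equal or not, in the same interval, or
\item $abc$ has more than $100r$ distinct prime factors, or
\item one of $a,b,c$ has no large prime factor.
\end{itemize}
There are $O(H^3L^{-9})$ of these in $[1,H]^3$. Indeed, the first kind
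number $O(H^3\eta r)$, the second are covered by the mean value of the
divisor function, and the third by the standard bound for smooth numbers.

Given a remaining triple, keep its small prime factors fixed and let each
other prime factor range over its cell. The resulting set is a \emph{box}.
The boxes that meet $[1,H]^3$ without lying in it contain $O(H^3\eta r)$
triples in all, and we discard them too.

We give each box the uniform probability measure, so that its non-small
primes are independent random variables. Admissibility, $|\cP^\pm|$, $d$,
$w$ and the $3$-adic cube classes of $a,b,c$ are constant on a box. By
matching primes in the same cell we identify the spaces
$\langle3,\cP\rangle$ for all its triples. In an admissible box $n$ and $t$
are then fixed vectors. A non-small $p\in\cP$ has $\ell_p(n)=1$, while
$\ell_p(t)$ is $-1$, $1$ or $0$ according as $p$ divides $a$, $b$ or $c$. We
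call $\ell_p(t)$ the \emph{type} of $p$.

Divide the primes up to $H$ into the hundred \emph{windows}
$(i-1)/100\le\alpha(p)<i/100$. A box is \emph{typical} if, for each window
and each reduced class modulo $9$, each of $a,b,c$ has between $0.99r/1800$
and $1.01r/1800$ prime divisors in that window and class. Let $k_1$ be the
number of middle primes in $\cP$, and put $k_0=|\cP|-k_1$.

\begin{lemma}\label{atypical}
If $\eps$ is small enough, the sum of $3^{k_0-k_1}$ over all triples in
atypical boxes is $o(H^3/L^2)$.
\end{lemma}
\begin{proof}
We have $3^{k_0-k_1}\le g(a)g(b)g(c)$, where $g$ is strongly multiplicative,
with $g(p)=1/3$ for middle $p$ and $g(p)=3$ otherwise. In an atypical box
one of the $1800$ counts, say $\nu$, satisfies
$\theta^{\nu-\theta r/1800}\ge1$ with $\theta=1.01$ or $\theta=0.99$, being
too large in the first case and too small in the second. Insert this
factor, and apply in each variable the bound
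$\sum_{a\le H}h(a)\ll HL^{-1}\exp(\sum_{p\le H}h(p)/p)$ for non-negative
strongly multiplicative $h$ bounded at primes \cite[Theorem 01]{HT}. The
sum is
\[
 \ll H^3L^{-2-(\theta\log\theta-\theta+1)/1800+O(\eps)},
\]
and $\theta\log\theta-\theta+1>0$.
\end{proof}

Call a quantity \emph{negligible} if it is $O(\exp(-L^\varrho))$, uniformly
in the box, for some $\varrho>0$. Both $\varrho$ and the implied constant
may depend on a fixed level $j$. A negligible quantity stays negligible
after multiplication by $\exp(r^{O(1)})$. The reciprocal of the size of a
cell is negligible.

\begin{lemma}\label{chebotarev}
Let $Y\subset(P,(1+\eta)P]$ be a cell with $P\le H$.
\begin{enumerate}
\item Let $\theta$ be a non-real Hecke character of finite order, of a field
of bounded degree. Suppose that the discriminant of the field and the norm
of the conductor have logarithms $O(L^{-\eps/2}\log P)$. Then
$|Y|^{-1}\sum\theta(\mathfrak q)$, summed over prime ideals with norm in
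$(P,(1+\eta)P]$, is negligible.
\item Let $N\supset\QQ(\mu_9)$ be Galois over $\QQ$ and of bounded degree,
with $\Gal(N/K)$ a $3$-group and
$\log|\operatorname{disc}N|\ll L^{-\eps/2}\log P$. Let $\gamma$ be a central
element of $\Gal(N/\QQ)$ fixing $\mu_9$. Suppose that a function $\Psi$ on
$\Gal(N/\QQ)$ satisfies $|\Psi|\le1$ and
$\Psi(\gamma\sigma)=\omega^e\Psi(\sigma)$ for all $\sigma$, where
$3\nmid e$. Then the mean of $\Psi(\sigma)$, over $q\in Y$ and over $\sigma$
in the Frobenius class of $q$, is negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
A non-real character has no exceptional zero. So by
\cite[Theorems 5.13 and 5.35]{IK} and partial summation, the sum in (1) is
$O(P\exp(-\varrho L^{\eps/2}))$ for some $\varrho>0$.

For (2), average $\Psi$ over conjugacy classes and multiply it by the
indicator function of the relevant class modulo $9$. The result is a bounded
linear combination of irreducible characters on which $\gamma$ acts by
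$\omega^e$. The group is supersolvable, so each of these is induced from a
linear character of a subgroup. That subgroup contains $\gamma$, and the
linear character takes the value $\omega^e$ there. Now apply (1).
\end{proof}

In a typical box put
\[
 \cQ_1=\{p\in\cP:0.01\le\alpha(p)<0.97\},\qquad
 \cQ_2=\{p\in\cP:0.98\le\alpha(p)<0.99\}.
\]
We say that $S$ is \emph{good} if $t\in S$, $\dim S=d+1$, and the map
$(\ell_p)_{p\in\cQ_2}:S\to\FF_3^{\cQ_2}$ is onto.

\begin{lemma}\label{first}
In an admissible box we have $\PP(t\in S)\ll3^{-k_1^+}$, where $k_1^+$ is
the number of middle primes in $\cP^+$. If the box is also typical, then
\[
 \PP(S\text{ is good})\sim\PP(t\in S)\sim3^{-|\cP^+|}.
\]
\end{lemma}
\begin{proof}
For each $q\in\cP^+$ choose at random a prime $\mathfrak q\mid q$ of $K$.
Define $m_{qp}\in\FF_3$ by $(p/\mathfrak q)_3=\omega^{m_{qp}}$, for
$p\in\{3\}\cup\cP$ with $p\ne q$. The component of $\Lambda$ at $q$ is
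\[
 R_q(u)=\sum_{p\ne q}m_{qp}\Bigl(\ell_p(u)-\frac{\ell_q(u)}{\ell_q(n)}\ell_p(n)\Bigr).
\]
Call $m_{qp}$ \emph{free} if $p\prec q$, or $q\prec p$, or $q$ is small and
$\alpha(p)\ge2\eps$. We claim that, up to a negligible change in total
variation,
\begin{itemize}
\item[(a)] the free entries in the rows with $q$ small are uniformly
distributed, and independent of the other entries in those rows;
\item[(b)] the remaining free entries are uniformly distributed, and
independent of all other entries.
\end{itemize}
There are $O(r^2)$ entries, so it suffices to show that the relevant
Fourier coefficients are negligible.

For (a), fix the ideals $\mathfrak q$ above the small primes. The columns
of these rows are then independent. A non-trivial combination of the entries
in one column is a cubic Dirichlet character of $p$, whose conductor is prime
to $3$ and has logarithm $O(rL^\eps)$. Lemma \ref{chebotarev}(1) applies to
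its twists by characters modulo $9$.

For (b), take a Fourier coefficient containing $em_{qp}+e'm_{pq}$, where
$p\prec q$ and $(e,e')\ne(0,0)$. Entries belonging to an inert row are
omitted. Fix all other primes. No other entry depends on both $p$ and $q$.
After two applications of Cauchy--Schwarz it is enough to average over $q$
the character attached to
\[
 e(m_{qp}-m_{qp'})+e'(m_{pq}-m_{p'q}),
\]
for distinct $p,p'$ in one cell. If $e=0$ this is a cubic Dirichlet
character ramified at $p$. If $e\ne0$ it is the value at $\mathfrak q$ of a
cubic character of $K$, unramified outside $3pp'$. This character is
ramified above $p$, because complex conjugation negates its first part and
fixes its second. Lemma \ref{chebotarev}(1) again applies, and the claim
follows.

For middle $q$, the sum $R_q(t)$ has a non-zero coefficient at the free
entry $m_{qp}$, where $p$ is any large prime whose type differs from that of
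$q$. This gives the first assertion. In a typical box every window contains
primes of all three types, apart possibly from the first. Hence every
$R_q(t)$ has a non-zero coefficient at some free entry. Revealing the small
rows first, we obtain $\PP(t\in S)\sim3^{-|\cP^+|}$.

If $t\in S$ and $\Lambda$ is onto when restricted to
$\langle3,\cQ_1\rangle$, then $S$ is good. Otherwise, if $t\in S$, some
non-trivial combination $\theta+\sum e_qR_q$ vanishes on
$\langle3,\cQ_1\rangle$, where $\theta$ is a functional on the component at
$3$. Not all $e_q$ are zero, since $3$ and $\cQ_1$ generate
$\QQ_3^*/\QQ_3^{*3}$. Fix the combination, and choose $q$ with $e_q\ne0$,
not small if possible. At least $0.9r$ of the entries $m_{qp}$ with
$p\in\cQ_1$ are free, and the vanishing determines them in terms of the
other rows occurring in the combination. By (a) and (b), the probability
that this happens and that $R_{q'}(t)=0$ for all $q'\ne q$ is
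$O(3^{-|\cP^+|-0.9r})$. There are at most $9\cdot3^{|\cP^+|}\ll3^{0.6r}$
combinations, so the total is $o(3^{-|\cP^+|})$.
\end{proof}

\section{The distribution of the Cassels--Tate pairings}\label{pairings}
Let $G$ be the Galois group of the maximal pro-$3$ extension of $K$, and let
$\tau$ be complex conjugation. For $u\in K^*$ define $\chi_u:G\to\FF_3$ by
$g(u^{1/3})=\omega^{\chi_u(g)}u^{1/3}$.

For each prime $q\ne3$ choose a place of $\overline\QQ$ above $q$ and a
Frobenius element $\sigma_q$ for it. Let $v$ be the place of $K$ below it.
If $q$ is inert, put $y_v=\sigma_q^2$. If $q$ is split, put $y_v=\sigma_q$
and $y_{\bar v}=\tau\sigma_q\tau$; this also orders the two places above
$q$. For each finite place $v\ne\lambda$ of $K$ let $x_v$ be a generator of
the corresponding inertia subgroup of $G$, normalised so that
$\chi_u(x_v)=v(u)$. Finally, fix a decomposition group $D_\lambda\subset G$
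at $\lambda$, a finite set $\mathcal H$ of topological generators for it,
and $g_1,g_2\in D_\lambda$ dual to $\chi_\omega,\chi_\lambda$.

Let $F$ be the free pro-$3$ group on $g_1$, $g_2$ and the $x_v$, these
generators converging to $1$. The following is a standard presentation
(compare \cite[Chapter 11]{Koch}).

\begin{lemma}\label{presentation}
The map $F\to G$ is onto. For any lifts of the $y_v$ to $F$, the group $G$
is the quotient of $F$ by the relations $y_vx_vy_v^{-1}=x_v^{Nv}$.
\end{lemma}
\begin{proof}
Since $K$ has class number one, evaluation at the generators identifies
$H^1(G,\FF_3)=K^*/K^{*3}$ with a direct sum of copies of $\FF_3$, one for
each generator. So they form a minimal generating set. If the stated
relations did not suffice, the kernel of $F\to G$ would have a non-trivial
$F$-invariant $\FF_3$-valued character vanishing on them. Its transgression
is a non-zero element of $H^2(G,\FF_3)\subset\operatorname{Br}(K)[3]$. This
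element is trivial at each $v\ne\lambda$, since the stated relation presents
the local pro-$3$ Galois group. That contradicts reciprocity.
\end{proof}

Fix lifts to $F$ of all the $y_v$ and of the elements of $\mathcal H$. The
Magnus expansion $s\mapsto1+T_s$ of the generators attaches to each $y\in F$
and each word $I$ in the generators a coefficient $\mu(I;y)\in\ZZ_3$.

Now fix an admissible box and a level $j\ge1$. Let $\Sigma$ consist of
$g_1,g_2$ and the $x_v$ with $v$ above $\cP$. A \emph{symbol} is the residue
modulo $3^j$ of some $\mu(I;y)$, where $I$ is a word in $\Sigma$ of length
at most $2j$, and $y$ is either in $\mathcal H$ or is a $y_v$ with $v$ above
$\cP$. The symbol \emph{involves} the rational primes below the places that
occur in $I$, and below $v$ if $y=y_v$. As a function on the box it depends
only on the primes that it involves. There are $O(r^{2j+1})$ symbols.

Identify $W=E[3^\infty]$ with the corresponding group for the curve
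$x^3+y^3+z^3=0$. That curve has good reduction outside $3$, and its
$3$-torsion is defined over $K$. So, for a suitable identification of the
endomorphism ring with $\ZZ[\omega]$, the Galois group of $K$ acts on $W$
through the character $\rho=\rho_1\omega^{\chi_n}$ of $G$, where $\rho_1$ is
independent of $n$, unramified outside $\lambda$, and congruent to $1$
modulo $3$. Identify $W[\lambda]$ with $\FF_3$ so that $u\in S$ restricts to
the cocycle $\chi_u$. For $s\in\Sigma$, the values $\rho(s)$, and $\chi_u(s)$
for a fixed vector $u$, are constant on the box.

Any tuple $f\in W^\Sigma$ extends to a cocycle on $F$ that vanishes on the
other generators. By the Fox calculus,
\begin{equation}\label{fox}
 f(y)=\sum_{I}\sum_{s\in\Sigma}\mu(Is;y)\prod_{s'\in I}(\rho(s')-1)\,f(s),
\end{equation}
where $I$ runs over words in $\Sigma$. For $v$ above $\cP$ we have
$\rho(x_v)=\omega^{\pm1}$, and we put
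\begin{equation}\label{Delta}
 \Delta_v(f)=f(y_v)-\frac{\rho(y_v)-1}{\rho(x_v)-1}\,f(x_v).
\end{equation}
Note that $\rho(y_v)=\prod_s\rho(s)^{\mu(s;y_v)}$. So on $W[3^j]$ the
quotient in \eqref{Delta} is determined by the symbols $\mu(s;y_v)$.

\begin{lemma}\label{formula}
The spaces $S,V_2,\dots,V_j$ are determined by the symbols of length less
than $2j$. Suppose that $j=1$ or $V=\Sel[3]$, and let $u,u'\in S$ have
images in $V_j$. Then there is $f\in W[3^j]^\Sigma$, determined by $u$ and
those symbols, such that $\lambda^{2j-1}f(s)=\pm\chi_u(s)$ and
\begin{equation}\label{ct}
 \beta_j(u,u')=\pm\sum_{v\text{ above }\cP}v(u')\Delta_v(f)+\beta_\lambda .
\end{equation}
The signs depend only on $j$, and $\beta_\lambda$ is a function of $u'$ and
of the values $f(h)$, $h\in\mathcal H$. If $j=1$ we may take $f(s)=0$
whenever $\chi_u(s)=0$.
\end{lemma}
\begin{proof}
Let $f\in W^\Sigma$. For $v$ above $\cP$ we have $f(x_v^3)=0$, and so
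\[
 f(y_vx_v)-f(x_v^{Nv}y_v)=(1-\rho(x_v))\Delta_v(f).
\]
The other relations of Lemma \ref{presentation} impose no condition. Hence
$f$ descends to $G$ if and only if $\lambda\Delta_v(f)=0$ for all $v$ above
$\cP$. Suppose that it does. As $W$ is divisible, we may subtract a
coboundary to make $f(x_v)=0$. Thus $f$ is cohomologous at $v$ to the
unramified homomorphism into $W[\lambda]$ sending Frobenius to
$\Delta_v(f)$, and it is trivial at $v$ if and only if $\Delta_v(f)=0$. At
places not above $\{3\}\cup\cP$ a cocycle is trivial if and only if it is
unramified.

The Selmer condition at $v\neq\lambda$ is triviality. Therefore the cocycles
representing elements of $\Sel_{3^\infty}(E/K)$ are exactly the
$f\in W^\Sigma$ with all $\Delta_v(f)=0$ that satisfy the Kummer condition
at $\lambda$. The latter is a condition on the $f(h)$, $h\in\mathcal H$. It
is the same throughout the box, because $n$ is constant modulo $3$-adic
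cubes.

As $[K:\QQ]=2$, Selmer groups over $\QQ$ are the $\tau$-invariant parts of
those over $K$. So $u$ represents an element of $V_j$ if and only if there
is such a Selmer cocycle $f_0$ with $3^{j-1}f_0=\chi_u$. This forces $f_0$
to have values in $W[\lambda^{2j-1}]$, so that only words $Is$ of length
less than $2j$ contribute to \eqref{fox}. This proves the first assertion.
It also lets us choose $f_0$ as a function of $u$ and those symbols.

Choose $f\in W^\Sigma$ with $\lambda f=f_0$. It descends to $G$, and
$\lambda^{2j-1}f=\pm\chi_u$ since $\lambda^2=-3\omega$. At each place $v$,
the image of $f$ in $H^1(K_v,E)$ is killed by $\lambda$, so it comes from
some $b_v\in H^1(K_v,E[\lambda])$. By Cassels' construction of the pairing
(see \cite{Cassels4}, \cite[\S I.6]{Milne} and, for isogenies,
\cite{Fisher}), the pairing over $K$ of $f_0$ with $u'$ is
$\pm\sum_v\operatorname{inv}_v(b_v\cup u')$. By the adjointness of
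restriction and corestriction it is also $2\beta_j(u,u')$. For $v$ above
$\cP$ take for $b_v$ the unramified homomorphism found above, whose
contribution is $\pm v(u')\Delta_v(f)$. For the other $v\ne\lambda$ take
$b_v=0$. The term at $\lambda$ gives $\beta_\lambda$.
\end{proof}

An element $\xi\in\wedge^2V_j$ can be evaluated on $\beta_j$, and also on a
pair of linear functionals. For non-small $p,q\in\cP$ the difference
$\ell_q-\ell_p$ is a functional on $V$. We put
\[
 \xi(p,p',q)=\xi(\ell_{p'}-\ell_p,\,\ell_q-\ell_p).
\]
The next lemma is the heart of the paper.

\begin{lemma}\label{key}
In an admissible box, let $\cA$ be the event that $S,V_2,\dots,V_j$ take
prescribed values, with $\dim S=d+1$ if $j>1$. Let $\xi\in\wedge^2V_j$. Then
$\EE\bigl(1_\cA\,\omega^{\beta_j(\xi)}\bigr)$ is negligible in each of the
following cases.
\begin{itemize}
\item[(A)] There are distinct $p_1,\dots,p_{2j}\prec q$ in $\cP$ such that
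$\ell_{p_i}-\ell_{p_1}$ vanishes on $V_j$ for $i<2j$, and
$\xi(p_1,p_{2j},q)\ne0$.
\item[(B)] We have $j=1$, and there are $p\prec q$ in $\cP$ such that the
contraction of $\xi$ with $\ell_q-\ell_p$ is non-zero and is represented by
a product $u$ of small primes.
\end{itemize}
\end{lemma}
\begin{proof}
We begin with (A). Put $m=2j$ and $\bp=(p_1,\dots,p_m)$. Fix all primes of
the box other than the $m+1$ variables $\bp,q$. Lift $V_j$ to the subspace
of $S$ on which $\ell_{p_1}=0$. Choose a basis $u_1,u_2,\dots$ for which
$\ell_{p_m}$ and $\ell_q$ are the first two coordinate functions. Then
\[
 \beta_j(\xi)=\sum_{h<k}\xi_{hk}\beta_j(u_h,u_k),\qquad \xi_{12}\ne0 .
\]

A symbol that involves all the variables has the form $\mu(Is;y_v)$, with
$Is$ of length $m$ and with each variable occurring exactly once. Such
symbols do not affect $\cA$, $f$, $\beta_\lambda$ or the quotient in
\eqref{Delta}. Since $\rho(s')-1=\lambda$ for $s'\in I$, equations
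\eqref{fox} and \eqref{ct} show that this symbol enters $\beta_j(u_h,u_k)$
linearly, with coefficient $\pm v(u_k)\chi_{u_h}(s)$. For $h<k$ the
coefficient vanishes unless $(h,k)=(1,2)$, $v\mid q$, and $s=x_w$ with
$w\mid p_m$. Hence on $\cA$ we have
\begin{equation}\label{top}
 \beta_j(\xi)=e\sum_{v\mid q}\Phi(\bp;y_v)+\beta',
\end{equation}
where $e\ne0$, and $\beta'$ is a function of the symbols that omit at least
one variable. Here $\Phi(\bp;y)$ is the sum of
$\mu(x_{w_1}\cdots x_{w_m};y)$ over all tuples of places with $w_m\mid p_m$
and with $w_1,\dots,w_{m-1}$ lying above $p_1,\dots,p_{m-1}$ in some order.

Split the expectation into $\exp(O(r^{m+1}))$ parts, according to the values
of the symbols that omit a variable. On each part $1_\cA$ and $\beta'$ are
constant. The indicator function of a part is a product of $m+1$ functions,
each independent of one variable. Define the \emph{colour} of $\bp$ to be
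the list of symbols that involve no primes other than $p_1,\dots,p_m$. It is
constant on each part. By $m+1$ applications of Cauchy--Schwarz, the
$2^{m+1}$-th power of the modulus of each part is at most
\begin{equation}\label{cube}
 \EE_{\bp,\bp'}\,1_{\mathrm{mono}}(\bp,\bp')\,
 \Bigl|\EE_q\,\omega^{e\sum_{v\mid q}\Phi^*(y_v)}\Bigr|^2 .
\end{equation}
Here $1_{\mathrm{mono}}$ requires all $2^m$ vertices of the cube
$\prod_i\{p_i,p_i'\}$ to have the same colour, and $\Phi^*$ is the
alternating sum of $\Phi$ over these vertices. The cubes with $p_i=p_i'$ for
some $i$ contribute negligibly. Consider any other monochromatic cube.

Let $R$ be the quotient of the free algebra
$\FF_3\langle X_1,\dots,X_m\rangle$ by the monomials with a repeated letter,
as in Milnor's theory of link homotopy \cite{Milnor}. Define a homomorphism
$\Theta:F\to R^*$ by
\[
 \Theta(x_w)=1+X_i\quad(w\mid p_i),\qquad
 \Theta(x_w)=1-X_i\quad(w\mid p_i'),
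\]
sending all other generators to $1$. Then $\Phi^*(y)$ is the sum of the
coefficients in $\Theta(y)$ of the monomials of degree $m$ that end in
$X_m$.

Let $w$ lie above $p_i$ or $p_i'$. In $\Theta(y_w)$, the coefficient of a
non-empty monomial without $X_i$ is an alternating sum over a subcube. Its
terms are equal, by the colour condition, so it vanishes. Thus
$\Theta(y_w)-1$ lies in the ideal generated by $X_i$, and so commutes with
$X_i$. Also $(1\pm X_i)^3=1$. By Lemma \ref{presentation}, $\Theta$ descends
to $G$. Its linear part is $\sum_i\chi_{p_i/p_i'}X_i$, as one checks on the
generators, using that $p_i/p_i'$ is a $3$-adic cube.

Let $N$ be the Galois closure over $\QQ$ of the field generated by $\mu_9$
and the fixed field of $\ker\Theta$. It has bounded degree and is unramified
outside $3\prod p_ip_i'$. Since $p_i\prec q$, its discriminant satisfies the
hypothesis of Lemma \ref{chebotarev}(2) for the cell $Y$ of $q$. Choose
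$s_i=x_{w_i}$ with $w_i\mid p_i$, and put
\[
 \gamma=[s_1,[s_2,\dots,[s_{m-1},s_m]\dots]].
\]
The image under $\Theta$ of such a commutator depends only on the linear
parts of its entries. Conjugation by $\tau$ negates these, and $m$ is even.
Therefore
\[
 \Theta(\tau\gamma\tau)=\Theta(\gamma)=1+[X_1,[X_2,\dots,[X_{m-1},X_m]\dots]].
\]
This is central in $R$, so $\gamma$ is central in $\Gal(N/\QQ)$. It fixes
$\mu_9$, being a commutator. The only monomial of the bracket that ends in
$X_m$ is $X_1\cdots X_m$, whence $\Phi^*(\gamma g)=\Phi^*(g)+1$.

Now $\sum_{v\mid q}\Phi^*(y_v)$ equals
$\Phi^*(\sigma_q)+\Phi^*(\tau\sigma_q\tau)$ if $q$ is split, and
$\Phi^*(\sigma_q^2)$ if $q$ is inert. In both cases the inner summand in
\eqref{cube} is $\Psi(\sigma_q)$, for a function $\Psi$ on $\Gal(N/\QQ)$
with $\Psi(\gamma\sigma)=\omega^{2e}\Psi(\sigma)$.

The function $\Psi$ need not be a class function, so we randomise. Enlarge
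\eqref{cube} by including every non-degenerate cube for which $\Theta$
descends to $G$. This condition, and the resulting $\Psi$, do not depend on
the places chosen above the primes of $Y$, since $\Theta$ is unramified
there. Nor does the expectation that we wish to bound. We may therefore
average over independent Haar-random conjugates of the $\sigma_q$, $q\in Y$.
The mean of $|\EE_q\Psi(\sigma_q)|^2$ is then at most $1/|Y|$ plus the
squared modulus of the mean in Lemma \ref{chebotarev}(2). So it is
negligible, which proves (A).

For (B), the variables are $p$ and $q$. Lift $V$ to the subspace on which
$\ell_p=0$. We can write $\xi=\pm u\wedge u'+\xi'$, where $\ell_q(u')=1$ and
$\xi'\in\wedge^2(\ker\ell_q)$. Evaluate each term by \eqref{ct}. The first
argument always lies in $\ker\ell_p\cap\ker\ell_q$, so we may take
$f(x_w)=0$ for $w\mid pq$. Then $\beta_\lambda$ and the $\Delta_v(f)$ with
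$v\nmid pq$ are functions of symbols that omit a variable. The $\Delta_v(f)$
with $v\mid p$ have coefficient zero. Those with $v\mid q$ occur only in
$\beta_1(u,u')$, and for them the second term of \eqref{Delta} vanishes. So
\eqref{top} holds with
\[
 \Phi(p;y)=\sum_{w\mid p}\sum_{s\in\Sigma}\chi_u(s)\,\mu(x_ws;y).
\]

The event $\cA$ is determined by the entries of the matrix in Lemma
\ref{first}, formed with the places chosen in this section. Only $m_{qp}$
and $m_{pq}$, if present, depend on both variables. We split according to
all the other entries and the symbols that omit a variable, and detect these
two entries by additive characters. This multiplies the summand by
$\omega^{e'\chi_p(\sigma_q)+e''\psi_p(\sigma_q)}$, where $\psi_p$ is a cubic
character of $\Gal(\overline\QQ/\QQ)$ of conductor $p$, and absent entries
are omitted. On $\cA$ we have $\chi_u(y_w)=0$ for $w\mid p$, by Lemma
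\ref{conditions}, and we restrict to such $p$. The colour of $p$ is now the
list of the values $\chi_p(y_w)$, for $w$ above the small primes of $\cP$.

Two applications of Cauchy--Schwarz lead to the analogue of \eqref{cube},
with a pair $p\ne p'$ of the same colour. Take $m=2$ in the definition of
$R$. Let $\Theta(x_w)=1+X_1$ for $w\mid p$, let $\Theta(x_w)=1-X_1$ for
$w\mid p'$, and let $\Theta(s)=1+\chi_u(s)X_2$ for the other generators. The
relations above $p,p'$ hold because $\chi_u(y_w)=0$ there. Those above the
small primes hold because $\chi_{p/p'}(y_w)=0$ there. So $\Theta$ descends
to $G$, its linear part is $\chi_{p/p'}X_1+\chi_uX_2$, and $\Phi^*$ is its
coefficient of $X_1X_2$.

Define $N$ as before, adjoining the fields of $\psi_p$ and $\psi_{p'}$ if
they occur. The small primes add $O(rL^\eps)$ to the logarithm of its
discriminant, which is admissible since $\alpha(q)\ge2\eps$. Take
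$\gamma=[x_w,s^{\pm1}]$, where $w\mid p$, $s\in\Sigma$ and
$\chi_u(s^{\pm1})=1$. The additional characters are trivial on this
commutator, and the argument ends exactly as in (A).
\end{proof}

\section{The density of soluble Fermat cubics}\label{density}
We first give an upper bound that holds in every box.

\begin{lemma}\label{crude}
In an admissible box, $C_t$ is unobstructed with probability
$O(3^{k_0-k_1})$.
\end{lemma}
\begin{proof}
We may assume that $\cP$ contains a middle prime $p$. Choose a large prime
$q\in\cP$ of another type. If $C_t$ is unobstructed, then $t\in S$ and $t$
lies in the radical of $\beta_1$. For each value of $S$ containing $t$, the
latter event has indicator function
\[
 |V|^{-1}\sum_{u\in V}\omega^{\beta_1(t,u)}.
\]
Modulo $n$ and $t$ we may normalise $u$ so that $\ell_p(u)=\ell_q(u)=0$. If
then $\ell_{p'}(u)\ne0$ for some middle $p'$, we have
$(t\wedge u)(p,p',q)\ne0$, and Lemma \ref{key}(A) applies. There are at most
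$3^{k_0+2}$ other $u\in V$, while $|V|\ge3^{|\cP^-|-2}$. The number of
possible $S$ is $\exp(O(r^2))$. So, up to a negligible error, the
probability is $\ll3^{k_0-|\cP^-|}\,\PP(t\in S)$. Now apply Lemma
\ref{first}.
\end{proof}

\begin{lemma}\label{sharp}
Uniformly for typical admissible boxes, the probability that $C_t$ is
unobstructed is
\[
 \bigl(1-(-1)^d+o(1)\bigr)\,w(\ba).
\]
The same is true of the probability that $C_t$ is unobstructed and $\Sel$
has corank one.
\end{lemma}
\begin{proof}
By Lemma \ref{first} we need only consider good values $A$ of $S$, as far
as the main term is concerned; the other values are dealt with at the end.
Fix such an $A$. Then $V=\Sel[3]$ has dimension $d\ge0.48r$. For $i=1,2$ put
\[
 B_i=\{u\in V:\ \ell_p(u)\text{ is the same for all }p\in\cQ_i\}.
\]
Then $\dim B_1\le0.05r$, the codimension of $B_2$ is $|\cQ_2|-1\gg r$, and
$t\notin B_1\cup B_2$. Fix large integers $D$ and $J$. Call a subspace
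$U\subset V$ \emph{regular} if $\dim U\le D$ and $U\cap B_1=U\cap B_2=0$.

\smallskip
\emph{The first pairing.} We show that Lemma \ref{key} applies to every
$\xi\in\wedge^2V$ outside $\wedge^2B_1$. The annihilator of $B_1$ is spanned
by the $\ell_{p'}-\ell_p$ with $p\prec p'$ in $\cQ_1$. One of these has a
non-zero contraction $u$ with $\xi$, and we normalise $\ell_p(u)=0$. If $u$
is a product of small primes we are in case (B). Otherwise
$\xi(p,p',p'')\ne0$ for some non-small $p''$. If $\alpha(p'')\ge0.975$ we
are in case (A). If not, take $q\in\cQ_2$. The identity
\[
 \xi(p,p',p'')=\xi(p,p',q)+\xi(p',p'',q)+\xi(p'',p,q)
\]
again puts us in case (A).

\smallskip
\emph{The higher pairings.} Let $2\le j<J$, and suppose that the prescribed
value of $V_j$ is regular. Then case (A) applies to every non-zero
$\xi\in\wedge^2V_j$. Indeed, as $|\cQ_1|\gg r$ and $\dim V_j\le D$, there are
$p_1,\dots,p_{2j-1}\in\cQ_1$ such that all $\ell_{p_i}-\ell_{p_1}$ vanish on
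$V_j$. By regularity, the $\ell_p-\ell_{p_1}$ with $p\in\cQ_1$ span the dual
of $V_j$, and so do those with $p\in\cQ_2$. Hence $\xi(p_1,p_{2j},q)\ne0$ for
some $p_{2j}\in\cQ_1$ and $q\in\cQ_2$.

\smallskip
\emph{A random model.} Let the restriction of $\beta_1$ to $B_1$ have its
true distribution given $S=A$. Extend it uniformly at random to an
alternating form on $V$. For each $j\ge2$, let $V_j$ be the radical of
$\beta_{j-1}$, and choose $\beta_j$ uniformly among the alternating forms on
$V_j$. Write $\PP^*$ for probabilities in this model. By Fourier inversion
and the two steps above,
\begin{equation}\label{transfer}
 \PP(S=A,\ \mathcal E)=\PP(S=A)\,\PP^*(\mathcal E)+\text{(negligible)}
\end{equation}
for every event $\mathcal E$ that depends only on $V_2$. The same holds for
every event that depends only on $V_2,\dots,V_J$ and requires $V_2$ to be
regular.

We now compute in the model. As $t\notin B_1$, we have
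$\PP^*(t\in V_2)=3^{1-d}$. Condition on $t\in V_2$. A given non-zero
$u\in B_1$ then lies in $V_2$ with probability at most $3^{\dim B_1+1-d}$. So
$V_2\cap B_1=0$ with conditional probability $1-o(1)$. In that case each
$u\in V_2\setminus\langle t\rangle$ is independent of $t$ modulo $B_1$. A
given $u$ with this property lies in $V_2$ with conditional probability
$3^{2-d}$. Summing over $u\in V$ and over $u\in B_2$, we find that
\begin{equation}\label{irregular}
 \PP^*(t\in V_2,\ V_2\text{ is not regular})=\bigl(O(3^{-D})+o(1)\bigr)3^{-d}.
\end{equation}

Almost surely $V_\infty=\bigcap V_j$ has dimension $0$ or $1$, according as
$d$ is even or odd. Given any value of $V_2$ of dimension at most $D$, the
probability that $V_J\ne V_\infty$ is at most some $\varrho(D,J)$, which
tends to $0$ as $J\to\infty$. The model is invariant under the automorphisms
of $V$ that fix $B_1$ pointwise, and these act transitively on
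$V\setminus B_1$. Moreover
$\PP^*(V_2\cap B_1\ne0)\le3^{2\dim B_1-d}=o(1)$. Since a line has two
generators,
\[
 \PP^*(V_\infty=\langle t\rangle)=\bigl(1-(-1)^d+o(1)\bigr)3^{-d}.
\]
Together with \eqref{transfer} and \eqref{irregular}, this shows that both
$\PP(S=A,\ t\in V_J)$ and $\PP(S=A,\ V_J=\langle t\rangle)$ equal
\begin{equation}\label{final}
 \bigl(1-(-1)^d+O(3^{-D}+\varrho(D,J))+o(1)\bigr)\,3^{-d}\,\PP(S=A),
\end{equation}
up to negligible errors.

If $C_t$ is unobstructed, then $t\in V_J$. Conversely, suppose that
$V_J=\langle t\rangle$. An alternating form on a line is zero, so
$V_j=\langle t\rangle$ for all $j\ge J$. Hence $C_t$ is unobstructed and
$\Sel$ has corank one. Sum \eqref{final} over good $A$ using Lemma
\ref{first}, and let first $H$, then $J$ and then $D$ tend to infinity. This
gives the stated main term.

\smallskip
\emph{The remaining values of $S$.} Let $A$ be any value of $S$ that
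contains $t$ but is not good. Then $\dim V\ge d$, and we still have
$\dim B_1\le0.05r$ and $t\notin B_1$. The argument for the first pairing did
not use goodness. For $u\notin\langle t\rangle$ we have
$t\wedge u\notin\wedge^2B_1$. Expanding the indicator function as in Lemma
\ref{crude}, we see that the probability that $S=A$ and $t$ lies in the
radical of $\beta_1$ is at most $3^{1-d}\,\PP(S=A)$, up to a negligible
error. By Lemma \ref{first} these terms sum to
$o(3^{-d-|\cP^+|})=o(w(\ba))$.
\end{proof}

We can now finish the proof of Theorem \ref{div}. The discarded triples
contribute $O(H^3L^{-9})$, both to the count and to the sums in Lemma
\ref{mean}. By Lemmas \ref{atypical} and \ref{crude}, and since
$w(\ba)\ll3^{k_0-k_1}$, the atypical boxes contribute $o(H^3/L^2)$ to each.
Boxes that are not admissible contribute nothing. Restoring the signs of
$a,b,c$, we obtain from Lemmas \ref{sharp} and \ref{mean} that
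\[
 M_{3,\mathrm{div}}(H)=8\sum_{a,b,c\le H}\bigl(1-(-1)^d+o(1)\bigr)w(\ba)
 +o\Bigl(\frac{H^3}{L^2}\Bigr)\sim C\,\frac{H^3}{(\log H)^2}.
\]
The same formula holds for the unobstructed curves whose Jacobian has Selmer
corank one. This proves Theorem \ref{div}, and Proposition \ref{converse}
then gives Theorem \ref{main}.

\end{document}
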